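\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\renewcommand{\L}{\mathbb L}
\newcommand{\M}{\mathbb M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qab}{\mathbb Q^{\mathrm{ab}}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
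\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{A uniform bound for the number of twisted\\ rational zeros of a linear recurrence sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bilu, Luca, Nieuwveld, Ouaknine and Worrell proved that the twisted rational zeros of a non-degenerate linear recurrence sequence in characteristic~$0$ form a finite set. We bound the size of this set by $c^sm^c$, where $m$ is the order, $s$ is the number of distinct characteristic roots, and $c$ is an absolute constant. Even for ordinary integral zeros, the best published bound in this generality is doubly exponential in~$m$.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Consider a non-zero linear recurrence sequence (LRS) $U$ of minimal order~$m$ over a field~$\K$ of characteristic~$0$. It has a Binet expansion
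\begin{equation}\label{ebinet}
U(n)=f_1(n)\lambda_1^n+\cdots+f_s(n)\lambda_s^n,\qquad \sum_{i=1}^s(\deg f_i+1)=m,
\end{equation}
with distinct \emph{roots} $\lambda_i\in\overline\K^\times$ and non-zero polynomials $f_i\in\overline\K[z]$. The sequence is \emph{non-degenerate} if none of the quotients $\lambda_i/\lambda_j$ with $i\ne j$ is a root of unity, and \emph{simple} if $s=m$.

\subsection{Twisted rational zeros}

Following Bilu, Luca, Nieuwveld, Ouaknine and Worrell~\cite{BLNOW}, we say that $a\in\Q$ is a \emph{twisted rational zero} (TRZ) of~$U$ if
\begin{equation}\label{etrz}
\xi_1f_1(a)\lambda_1^a+\cdots+\xi_sf_s(a)\lambda_s^a=0
\end{equation}
for some roots of unity $\xi_i$, which may depend on~$a$. The choice of the rational powers~$\lambda_i^a$ is immaterial. The main result of that article is the following extension of the Skolem--Mahler--Lech Theorem.

\begin{theorem}[{\cite[Theorem~1.9]{BLNOW}}]\label{thold}
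The set of TRZs of a non-degenerate LRS is finite.
\end{theorem}

Its proof bounds the denominator of~$a$ and the orders of the twists, and then applies the Skolem--Mahler--Lech Theorem to finitely many auxiliary sequences. The number of these sequences depends on the field and on how divisible the $\lambda_i/\lambda_j$ are in it. So the proof gives no estimate in terms of the order alone.

\subsection{Uniformity}

We prove such an estimate.

\begin{theorem}\label{thmain}
There is an effectively computable absolute constant~$c$ such that a non-degenerate LRS of order~$m$ with $s$ distinct roots, over any field of characteristic~$0$, has at most $c^sm^c$ twisted rational zeros.
\end{theorem}

Thus the number of TRZs is always $\exp(O(m))$, and it is polynomial in~$m$ when $s=O(\log m)$. Integral zeros are TRZs, and so are rational $p$-adic zeros \cite[Theorem~3.5]{BLNOW}. This gives the following consequence.

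\begin{corollary}
Let $U$ be as in Theorem~\ref{thmain}.
\begin{enumerate}
\item The equation $U(n)=0$ has at most $c^sm^c$ solutions $n\in\Z$.
\item Suppose that $U$ is $\Q$-valued. At most $c^sm^c$ numbers $a\in\Q$ have the following property: for some prime~$p$ at which all the roots are units, there are integers $n_k$ with $n_k\to a$ and $U(n_k)\to0$ in~$\Q_p$.
\end{enumerate}
\end{corollary}

The first bound for the number of integral zeros depending only on~$m$ is due to Schmidt~\cite{Sc99}, and is triply exponential. The best published one is $\exp\exp(70m)$, due to Amoroso and Viada~\cite{AV11}. For simple sequences,~\eqref{etrz} is a linear equation in a multiplicative group of rank~$1$. In that case a uniform bound for the TRZs follows from the theorem of Evertse, Schlickewei and Schmidt~\cite{ESS02}, and its refinement in~\cite{AV09} gives $\exp(O(m^5\log m))$. For sequences with multiple roots we know of no earlier uniform bound for the TRZs.

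Two recent preprints deal with other aspects of the subject. Bacik~\cite{Ba26} studies which TRZs are $p$-adic zeros, answering two questions from~\cite{BLNOW}. Baccetti~\cite{Bac26} announces a computable bound for the size of the zeros of an integer LRS, depending on its coefficients. We use neither.

\subsection{The method}

The main difficulty is that the rational number~$a$, and with it $f_i(a)$, might have much larger height than~$\lambda_i^a$. In Sections~\ref{sgalois} and~\ref{sdenom} we show that, at the cost of a factor $m^{O(1)}$, the TRZs can be turned into integers whose differences have negligible height. As in~\cite{La84,BLNOW}, this uses Kummer theory. The uniformity comes from playing a Lehmer-type lower bound against B\'ezout's inequality, an idea of Bombieri, Masser and Zannier~\cite{BMZ99}.

In Sections~\ref{sscales} and~\ref{scount} we count these integers with the interval form of the Subspace Theorem due to Evertse and Ferretti~\cite{EF13}. In an extremal counterexample, every sizeable set of solutions spans a subspace of small codimension. We arrange the estimates so that all losses depend on this codimension, and not on~$s$.

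\section{Preliminaries}

The constants $c_1,c_2,\ldots$ and those implied by $O(\cdot)$ and~$\ll$ are absolute and effective. We view $\Qb$ as a subfield of~$\C$, and write $\Qab$ for the field generated by all roots of unity.

For vectors $x,y$ we write $xy$ for the coordinatewise product and $x\cdot y=\sum x_iy_i$. The vector $x_I$ is obtained from~$x$ by replacing the coordinates outside~$I$ by~$0$. A vanishing sum is \emph{primitive} if no non-empty proper sub-sum vanishes.

\subsection{Heights}

For a non-zero $x\in\Qb^n$, let $\h(x)$ be its absolute logarithmic projective height, defined with the maximum norm at every place. The height of a number~$\gamma$, or of a point $\gamma\in\Gm^n$, is $\h(1,\gamma)$. The height of a tuple of polynomials is that of the vector of all its coefficients. We use the following standard facts freely.

\begin{itemize}
\item The height does not increase when coordinates are deleted, and does not change when they are multiplied by roots of unity. We have $\h(xy)\le\h(x)+\h(y)$, and $\h(x_i/x_j)\le\h(x)\le\sum_l\h(x_l/x_j)$ if $x_j\ne0$.
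\item If $p$ is a tuple of polynomials of degree $<m$, and $n\in\Z$ satisfies $p(n)\ne0$, then $\h(p(n))\le\h(p)+m\log(2+|n|)$.
\item Suppose a matrix has $e$ rows, each of height at most~$H$. A non-zero vector whose entries are, up to sign, $e\times e$ minors or zeros has height at most $e(H+\log e)$. If each row is a tuple of polynomials with $m$ coefficients in all, the bound is $e(H+\log m)$.
\end{itemize}

We need a weak form of the main theorem of~\cite{AZ00}.

\begin{theorem}[Amoroso, Zannier]\label{thaz}
If $\gamma\in\Qb^\times$ is not a root of unity and $D=[\Qab(\gamma):\Qab]$, then $\h(\gamma)\ge(c_1D^2)^{-1}$.
\end{theorem}

\subsection{Primitive zeros}\label{ssprim}

Every TRZ makes some sub-sum of~\eqref{etrz} a primitive vanishing sum. There are fewer than $2^s$ sub-sums, and those with one term account for fewer than~$m$ TRZs. So it suffices to prove a bound of the shape $c^sm^c$ for a \emph{finite} set $Z\subset\Q$ such that
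\begin{equation}\label{eprim}
\sum_{i=1}^sf_i(a)u_{ia}=0,\qquad u_{ia}=\xi_{ia}\lambda_i^a,
\end{equation}
is a primitive vanishing sum for every $a\in Z$. Here $s\ge2$, the $\xi_{ia}$ are roots of unity, $\deg f_i<m_i$ and $m=m_1+\cdots+m_s$.

We may assume that all the data are algebraic. Indeed, consider the $\Qb$-algebra generated by the coefficients of the~$f_i$, the $\lambda_i^{\pm1}$, the $u_{ia}$ and the inverses of the non-empty proper sub-sums in~\eqref{eprim}. It is the coordinate ring of an irreducible variety. Each non-constant function $\lambda_i/\lambda_j$ has modulus different from~$1$ on a dense open set of complex points, and the algebraic points are dense in the complex topology. Evaluation at a suitable algebraic point therefore preserves both primitivity and non-degeneracy.

We keep this setting until the end of Section~\ref{scount}, and put
$$
\lambda=(\lambda_1,\ldots,\lambda_s),\qquad f=(f_1,\ldots,f_s),\qquad \hh=\max_{i,j}\h(\lambda_i/\lambda_j)>0 .
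$$
An affine change of variable $a=a_0+qa'$, with $a_0,q\in\Q$ and $q>0$, replaces $\lambda_i$ by~$\lambda_i^q$ and $f_i(z)$ by $\lambda_i^{a_0}f_i(a_0+qz)$. It does not affect the quantities $|a-b|\hh$.

To \emph{normalize at} an element of~$Z$ means to translate this element to~$0$, and then to replace $\lambda_i$, $u_{ia}$, $f_i$ by $\lambda_i/\lambda_1$, $u_{ia}u_{10}/(u_{1a}u_{i0})$, $u_{i0}f_i$. After this,
\begin{equation}\label{enorm}
\lambda_1=u_{1a}=u_{i0}=1,\qquad \h(u_{ia})\le|a|\hh .
\end{equation}

\section{Conjugating the equations}\label{sgalois}

Since $a$ is rational, every Galois conjugate of the system~\eqref{eprim} has the same shape. In this section we show that $32m^2$ of these equations are incompatible if their conjugates have nearly uncorrelated arguments, and we draw two consequences.

\subsection{An orthogonality lemma}

The rescaling in the next proof is of the kind used by Barthe~\cite{Bar98} and Forster~\cite{Fo02}.

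\begin{lemma}\label{lorth}
Let $B\subset\Q$ have $N=32m^2$ elements. For $1\le i\le s$ and $a\in B$, let $M_{ia}\in\C^\times$ be fixed, and let $\omega_{ia}$ be random complex numbers of modulus~$1$ with
\begin{equation}\label{ecorr}
\left|\mathbf E\,\frac{\omega_{ia}\omega_{jb}}{\omega_{ja}\omega_{ib}}\right|\le\frac1N\qquad(i\ne j,\ a\ne b).
\end{equation}
Then the following holds with probability at least $3/4$. Whenever $|\theta_{ia}-1|\le1/(2s)$ for all $i$ and~$a$, the system
$$
\sum_{i=1}^sg_i(a)M_{ia}\omega_{ia}\theta_{ia}=0\qquad(a\in B)
$$
has only the zero solution in polynomials $g_i\in\C[z]$ with $\deg g_i<m_i$.
\end{lemma}

\begin{proof}
For $y\in\R^B$ consider the $m_i$ vectors $(e^{y_a/2}M_{ia}a^j)_{a\in B}$, where $0\le j<m_i$. Let $G_i(y)$ be their Gram determinant and $P_i$ the orthogonal projection onto their span. Then $\partial\log G_i/\partial y_a=P_i(a,a)$.

By the Cauchy--Binet and Vandermonde formulas, $G_i$ is a linear combination, with strictly positive coefficients, of all the functions $\exp\sum_{a\in J}y_a$ with $\#J=m_i$. As $m_i<N$, the function $\sum_i\log G_i$ tends to $+\infty$ at infinity on the hyperplane $\sum y_a=0$. Fix~$y$ at a minimum. There $\sum_iP_i(a,a)$ is independent of~$a$, and hence equals $m/N$.

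Put $P_i'=\Omega_iP_i\Omega_i^{-1}$, where $\Omega_i=\operatorname{diag}(\omega_{ia})_{a\in B}$. For the Hilbert--Schmidt norm we have
$$
\|P_i'P_j'\|^2=\sum_{a,b}P_i(a,b)P_j(b,a)\frac{\omega_{ia}\omega_{jb}}{\omega_{ja}\omega_{ib}} .
$$
Separating the terms with $a=b$ and applying Cauchy--Schwarz to the others, we get
$$
\mathbf E\sum_{i\ne j}\|P_i'P_j'\|^2\le N\Bigl(\frac mN\Bigr)^2+\frac1N\sum_{i,j}\sqrt{m_im_j}\le\frac1{16}.
$$
So $\sum_{i\ne j}\|P_i'P_j'\|^2\le1/4$ with probability at least $3/4$. When this happens, any vectors $v_i$ in the images of the~$P_i'$ satisfy $\|\sum v_i\|^2\ge\frac12\sum\|v_i\|^2$. Multiplying their coordinates by the~$\theta_{ia}$ changes $\sum v_i$ by a vector of squared norm at most $\frac14\sum\|v_i\|^2$. The new sum can therefore vanish only if all the $v_i$ do.
\end{proof}

\subsection{Short intervals}

The following equidistribution estimate is of a well-known type; compare~\cite{Bi97}.

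\begin{lemma}\label{lequi}
Let $\gamma\in\Qb^\times$ not be a root of unity, and let $\gamma_1,\ldots,\gamma_D$ be its conjugates over~$\Q$. Then $\mu=D^{-1}\sum_j\gamma_j/|\gamma_j|$ satisfies $|\mu|\ll\h(\gamma)^{1/8}$.
\end{lemma}

\begin{proof}
We may assume that $\h(\gamma)<\log2$, so that $D\ge2$. Write $\gamma_j=e^{l_j+\mathrm i\varphi_j}$ and $w_{jk}=e^{-|l_j-l_k|+\mathrm i(\varphi_j-\varphi_k)}$. Then $|\gamma_j-\gamma_k|=\max(|\gamma_j|,|\gamma_k|)\,|1-w_{jk}|$. The discriminant of the minimal polynomial of~$\gamma$ is a non-zero integer, so $\sum_{j\ne k}\log|1-w_{jk}|\ge-2D^2\h(\gamma)$.

Let $\rho=1-1/D$. Since $|1-\rho w|^2\ge\rho|1-w|^2$ for $|w|\le1$, we obtain
$$
\sum_{n\ge1}\frac{\rho^n}n\sum_{j,k}w_{jk}^n=-\sum_{j,k}\log|1-\rho w_{jk}|\ll D^2\h(\gamma)+D\log D .
$$
The inner sums on the left are non-negative, because $e^{-n|x|}$ is positive definite. The one with $n=1$ differs from $D^2|\mu|^2$ by at most $\sum|l_j-l_k|\le4D^2\h(\gamma)$. Thus $|\mu|^2\ll\h(\gamma)+D^{-1/2}$, and Theorem~\ref{thaz} gives $D^{-1/2}\ll\h(\gamma)^{1/4}$.
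\end{proof}

\begin{proposition}\label{pshort}
If $B\subset Z$ has $32m^2$ elements, then $\hh\diam B\ge m^{-c_2}$.
\end{proposition}

\begin{proof}
Put $T=\hh\diam B$ and normalize at an element of~$B$. For a Haar-random $\sigma\in\Gal(\Qb/\Q)$ put
$$
M_{ia}=1,\qquad\theta_{ia}=|\sigma(u_{ia})|,\qquad\omega_{ia}=\sigma(u_{ia})/\theta_{ia}.
$$
For $i\ne j$ and $a\ne b$, the number $u_{ia}u_{jb}/(u_{ja}u_{ib})$ is a root of unity times $(\lambda_i/\lambda_j)^{a-b}$. By Lemma~\ref{lequi}, the left side of~\eqref{ecorr} is $O(T^{1/8})$.

Also $\mathbf E|\log\theta_{ia}|\le2T$. So the probability that $|\theta_{ia}-1|>1/(2s)$ for some $i,a$ is $O(m^4T)$. If $T<m^{-c_2}$ with $c_2$ large, Lemma~\ref{lorth} shows that $\sigma(f)=0$ for some~$\sigma$, which is absurd.
\end{proof}

\subsection{Kummer characters}

\begin{proposition}\label{pkummer}
Suppose that the quotients $\lambda_i/\lambda_j$ lie in an extension $\L$ of~$\Qab$ of degree~$D$. Then there is a positive integer $n\le(c_1D^2\hh)^{s^2}$ such that $Z$ meets fewer than $32m^2$ cosets of $\frac1n\Z$.
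\end{proposition}

\begin{proof}
We may assume that $\lambda_1=1$. For $i\ne j$, the numbers $t\in\Q$ with $(\lambda_i/\lambda_j)^t\in\L$ form a group containing~$\Z$. It is well defined because $\L$ contains all roots of unity. By Theorem~\ref{thaz}, its non-zero elements satisfy $|t|\hh\ge(c_1D^2)^{-1}$. So this group is $\frac1{n_{ij}}\Z$ with $n_{ij}\le c_1D^2\hh$. Put $n=\prod n_{ij}$.

Suppose that $32m^2$ elements of~$Z$ lie in distinct cosets of $\frac1n\Z$. For a Haar-random $\sigma\in\Gal(\Qb/\L)$ put $M_{ia}=u_{ia}$, $\omega_{ia}=\sigma(u_{ia})/u_{ia}$ and $\theta_{ia}=1$. Each $\omega_{ia}$ is a character of the Galois group. The character in~\eqref{ecorr} is non-trivial, since $(\lambda_i/\lambda_j)^{a-b}\notin\L$, and so its mean is~$0$. Lemma~\ref{lorth} again gives $\sigma(f)=0$ for some~$\sigma$, a contradiction.
\end{proof}

\section{The denominators}\label{sdenom}

Let $\Lambda\ge1$. A set of integers is \emph{$\Lambda$-sparse} if its elements satisfy
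\begin{equation}\label{esparse}
|a-b|\hh\ge\Lambda\log(2+|a-b|)\qquad(a\ne b).
\end{equation}
The goal of this section is the following reduction.

\begin{proposition}\label{psparse}
After an affine change of variable, $Z$ contains a $\Lambda$-sparse set of integers~$Z_1$ such that $\#Z\le m^{O(1)}\Lambda^2(\#Z_1+1)$.
\end{proposition}

\subsection{A Wronskian}

The next lemma adapts a familiar argument over function fields; see, for instance,~\cite{EZ08}.

\begin{lemma}\label{lwr}
Let $\partial$ be a derivation of a field~$\M$ of characteristic~$0$, and let $B\subset\Q$ have at least $m^2$ elements. Let $g_i\in\M[z]$ satisfy $\deg g_i<m_i$, and let $y_{ia}\in\M^\times$ and $\omega_i\in\M$ satisfy $\partial y_{ia}=a\omega_iy_{ia}$. If $\sum_ig_i(a)y_{ia}$ is a primitive vanishing sum for every $a\in B$, then $\omega_1=\cdots=\omega_s$.
\end{lemma}

\begin{proof}
Suppose that the $\omega_i$ take at least two values. For each value~$\omega$, let $V_\omega$ be the span, over the constants of~$\partial$, of the coefficients of the $g_i$ with $\omega_i=\omega$. Put $d_\omega=\dim V_\omega$ and $d=\sum d_\omega\le m$. Consider
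$$
P(z)=\det\bigl((\partial+z\omega)^n\phi\bigr)\in\M[z].
$$
The rows are indexed by $0\le n<d$, and the columns by the pairs $(\omega,\phi)$ with $\phi$ in a fixed basis of~$V_\omega$. Clearly $\deg P<m^2$.

If $\omega_i=\omega_j$, then $y_{ia}/y_{ja}$ is a constant. So for $a\in B$ our relation reads $\sum_\omega\phi_\omega y_\omega=0$, where $\phi_\omega\in V_\omega$ and $\partial y_\omega=a\omega y_\omega$. By primitivity $\phi_\omega\ne0$. Differentiating gives $\sum_\omega y_\omega(\partial+a\omega)^n\phi_\omega=0$ for all~$n$. Hence $P(a)=0$ for all $a\in B$, and so $P=0$.

On the other hand, $(\partial+z\omega)^n=\sum_rb_{nr}(z)\partial^r$, where $b_{nr}$ is $\binom nr(z\omega)^{n-r}$ plus terms of degree less than $n-r$ in~$z$. The Wronskian matrix of a basis of~$V_\omega$ is invertible. Column operations over~$\M$ therefore turn the columns belonging to~$\omega$ into the columns $(b_{nr})_n$ with $r<d_\omega$, modified by $\M$-linear combinations of those with $r\ge d_\omega$. The top coefficient of the new determinant is the confluent Vandermonde determinant $\det\bigl(\binom nr\omega^{n-r}\bigr)\ne0$. This is a contradiction.
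\end{proof}

\subsection{Small points}

Let $n\ge2$, and embed $\Gm^n$ in~$\mathbb P^n$ in the usual way. A \emph{torsion coset} is a translate of a subtorus by a torsion point. For an equidimensional variety~$V$, let $\delta_0(V)$ be the least~$\delta$ such that $V$ is a union of irreducible components of an intersection of hypersurfaces of degree at most~$\delta$. Let $\HH(V,E)$ be the dimension of the space of functions on~$V$ given by polynomials of degree at most~$E$.

We use the bounds for~$\HH$ from~\cite{Ch89,CP99} (see also \cite[Section~2]{AV09}), and a slightly weakened form of the main theorem of~\cite{AV12}.

\begin{theorem}[Chardin; Chardin, Philippon]\label{thhilb}
Let $V$ be equidimensional of dimension~$d$, and put $\kappa=(n-d)(\delta_0(V)-1)$. Then
$$
\HH(V,E)\le\binom{E+d}d\deg V\quad(E\ge1),\qquad
\HH(V,E)\ge\binom{E-\kappa+d}d\deg V\quad(E>\kappa).
$$
\end{theorem}

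\begin{theorem}[Amoroso, Viada]\label{thav}
Let $V\subsetneq\Gm^n$ be defined by polynomials over~$\Q$ of degree at most~$\delta$, and put
$$
\theta(\delta)=\delta\bigl(935n^5\log(n^2\delta)\bigr)^{(n+1)^3}.
$$
Let $V_0\subset V$ be a $\Q$-irreducible subvariety in which the points of height at most $1/\theta(\delta)$ are Zariski dense. Then there is a $\Q$-irreducible union~$\BB$ of torsion cosets with $V_0\subset\BB\subset V$ and $\delta_0(\BB)\le\theta(\delta)$.
\end{theorem}

It is essential for us that $\theta$ does not depend on the heights of the equations. We also use B\'ezout's inequality, and the fact that a coordinate projection does not increase the degree of an affine variety~\cite{He83}.

For $u\in\Gm^n(\Qb)$, let $R_u$ be the lattice of those $e\in\Z^n$ for which $u^e$ is a root of unity. Let $H_u$ be the subtorus defined by the equations $y^e=1$, $e\in R_u$. Then $uH_u$ is the smallest torsion coset containing~$u$. Put
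$$
\eps(E)=(n\log3E)^{-c_3n^3},
$$
where $c_3$ is sufficiently large.

\begin{lemma}\label{lsmall}
Let $G=\sum_{e\in\EE}G_ey^e$ be a polynomial over~$\Q$ with exponents of total degree at most~$E$. Suppose that $\h(u^{e-e'})\le\eps(E)$ for all $e,e'\in\EE$. If $G(u)=0$, then $G$ vanishes on~$uH_u$.
\end{lemma}

\begin{proof}
We may assume that $G\ne0$. Fix $e_0\in\EE$, and let $l$ be the rank of $\EE-e_0$. Choose $e_1,\ldots,e_l\in\EE-e_0$ having an $l\times l$ minor of the largest possible absolute value~$\Delta$. Then $1\le\Delta\le(2E)^n$. By Cramer's rule, every $e\in\EE$ satisfies
$$
e-e_0=\sum_jx_j(e)\,e_j/\Delta,\qquad x_j(e)\in\Z,\quad|x_j(e)|\le\Delta.
$$
Extend $e\mapsto u^e$ to a homomorphism $\chi\colon\Q^n\to\Qb^\times$. The point
$$
w=\bigl(\chi(e_1/\Delta),\ldots,\chi(e_l/\Delta),1,\ldots,1\bigr)\in\Gm^n
$$
is a zero of the non-zero polynomial $\widetilde G=\sum_eG_e\prod_jy_j^{x_j(e)+\Delta}$, of degree at most $2n\Delta$. For $c_3$ large we have $\h(w)\le n\eps(E)/\Delta\le1/\theta(2n\Delta)$.

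By Theorem~\ref{thav}, applied to the Galois orbit of~$w$, the polynomial $\widetilde G$ vanishes on~$wH_w$. By linear independence of characters, $\sum G_eu^e=0$ when the sum is restricted to any one class modulo~$R_u$. This is equivalent to the assertion.
\end{proof}

\subsection{A short arithmetic progression}

\begin{proposition}\label{pprog}
Let $B\subset Z$ have $k=8m^4$ elements, and put $T=\hh\diam B$. Then at least $m^2$ elements of~$B$ lie in a progression $a_0+q\{0,1,\ldots,L\}$, where $a_0,q\in\Q$, $q>0$ and $\log L\le m^{O(1)}\log(2+T)$.
\end{proposition}

\begin{proof}
Normalize at an element of~$B$. Put $n=sk$, and regard $u=(u_{ia})_{i\le s,\,a\in B}$ as a point of~$\Gm^n$, with coordinate functions~$y_{ia}$. Let $\rho$ be the rank of $\Z^n/R_u$.

\medskip\noindent\emph{Step 1: a torsion coset of small degree.}
Let $V(E)$ be the common zero set of all polynomials over~$\Q$ of degree at most~$E$ which vanish on~$uH_u$. By~\eqref{enorm}, we have $y_{1a}=y_{i0}=1$ on~$V(E)$. Let $d(E)<n$ be the largest dimension of a torsion coset through~$u$ contained in~$V(E)$. This is a non-increasing function of~$E$.

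Put $A=\lceil2+T\rceil^{c_4n^5}$, with $c_4$ a large integer. There is $E\in\{A^2,\ldots,A^{n+1}\}$ with $d(E)=d(E/A)$; call this value~$d$. For $c_4$ large enough,
\begin{equation}\label{eE}
\theta(E/A)\le\frac E{2n},\qquad E>\Bigl(\frac{32n(1+T)}{\eps(E)}\Bigr)^n .
\end{equation}
Choose a torsion coset $uH\subset V(E)$ of dimension~$d$, and let $\BB\subset V(E)$ be the union of its Galois conjugates. Apply Theorem~\ref{thav} to $\BB\subset V(E/A)$. Since $d(E/A)=d$, the variety it provides is $\BB$ itself. Hence
\begin{equation}\label{edeg}
\delta_0(\BB)\le E/(2n),\qquad\deg H\le\deg\BB\le E^n .
\end{equation}

\medskip\noindent\emph{Step 2: the equations have many solutions in $uH$.}
Identify $\mathbb A^m$ with the space of tuples $g=(g_i)$ of polynomials with $\deg g_i<m_i$. In $\BB\times\mathbb A^m$ consider the $k$ quadratic equations
$$
\sum_ig_i(a)y_{ia}=0\qquad(a\in B),
$$
which have rational coefficients. Let $X$ be a geometrically irreducible component of their solution set passing through $(u,f)$. Let $Y\subset uH$ be the closure of its projection, and $Y'$ the union of the conjugates of~$Y$. Then $\deg Y'\le2^k\deg\BB$. We claim that
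\begin{equation}\label{edim}
\dim Y\ge d-\rho .
\end{equation}
Suppose not. Then Theorem~\ref{thhilb} and~\eqref{edeg} give
$$
\HH(Y',E)\le4^nE^{d-\rho-1}\deg\BB,\qquad \HH(\BB,E)\ge(2n)^{-n}E^d\deg\BB .
$$
Choose $\HH(\BB,E)$ monomials $y^e$ of degree at most~$E$ which are linearly independent on~$\BB$. They satisfy $\h(u^e)\le ET$. The function $e\mapsto\h(u^e)$ extends to a seminorm on the $\rho$-dimensional space $(\Z^n/R_u)\otimes\R$. By the usual packing argument, our exponents split into at most
$$
\bigl(1+4ET/\eps(E)\bigr)^\rho\le E^\rho\bigl(4(1+T)/\eps(E)\bigr)^n
$$
sets of diameter at most $\eps(E)$. By~\eqref{eE}, one of these sets has more than $\HH(Y',E)$ elements. So some non-zero polynomial~$G$ over~$\Q$ with exponents in this set vanishes on~$Y'$, and in particular at~$u$.

By Lemma~\ref{lsmall}, $G$ vanishes on $uH_u$, and hence on $V(E)\supset\BB$. This contradicts the independence of the monomials, and proves~\eqref{edim}.

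\medskip\noindent\emph{Step 3: a valuation.}
Let $\M=\Qb(X)$, and let $\M_0$ be the subfield generated over~$\Qb$ by the $y^e$ with $e\in R_u$. In $\M$, each $\sum_ig_i(a)y_{ia}$ is a primitive vanishing sum, since this is so at the point $(u,f)$.

Let $\partial$ be a derivation of $\M$ over~$\M_0$. If $N$ is a common denominator for~$B$, then $y_{ia}^{Nb}/y_{ib}^{Na}\in\M_0$. Together with $y_{1a}=y_{i0}=1$, this gives $\partial y_{ia}=a\omega_iy_{ia}$ for some $\omega_i\in\M$ with $\omega_1=0$. By Lemma~\ref{lwr}, all the $\omega_i$ vanish. As $\partial$ was arbitrary, the $y_{ia}$ are algebraic over~$\M_0$. So $\M_0$ has transcendence degree $\dim Y\ge d-\rho$.

Let $R\subset R_u$ be the lattice of characters trivial on~$H$. The group $R_u/R$ is free of rank $d-\rho$, and the monomials corresponding to a basis generate~$\M_0$. They are therefore algebraically independent. Give them values linearly independent over~$\Q$, and extend the resulting monomial valuation to~$\M$. We obtain a valuation~$v$, trivial on~$\Qb$, such that
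\begin{equation}\label{eval}
e\in R_u,\quad v(y^e)=0\quad\Longrightarrow\quad e\in R .
\end{equation}

\medskip\noindent\emph{Step 4: the progression.}
Let $v_i$ be the least valuation of a coefficient of~$g_i$. Reducing to the residue field, we see that $v(g_i(a))=v_i$ for all but fewer than $m_i$ rational numbers~$a$. In each vanishing sum $\sum_ig_i(a)y_{ia}$, two terms have the same valuation. So there are $i\ne j$ and a set $B'\subset B$ with $\#B'\ge(k-m)/s^2\ge m^2$ on which $v(y_{ia}/y_{ja})=v_j-v_i$.

Let $(e_a)_{a\in B'}$ be integers with $\sum e_a=\sum ae_a=0$. The character $\prod_a(y_{ia}/y_{ja})^{e_a}$ belongs to~$R_u$ and has valuation~$0$. By~\eqref{eval} it is trivial on~$H$. Consequently, for every cocharacter $(b_{la})\in\Z^n$ of~$H$, the function $a\mapsto b_{ia}-b_{ja}$ is affine on~$B'$.

The non-zero maximal minors of a basis of the cocharacter lattice are, up to sign, degrees of coordinate projections of~$H$. So they are at most $\deg H$ in absolute value. By Cramer's rule, the cocharacters with all $|b_{la}|\le\deg H$ span this lattice over~$\Q$. For one of them the affine function above is non-constant, since otherwise $(\lambda_i/\lambda_j)^{a-a'}$ would be a root of unity for $a,a'\in B'$.

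This function maps $B'$ to integers of absolute value at most $2\deg H$. In view of~\eqref{edeg}, we may take $L=4E^n$.
\end{proof}

\subsection{Proof of Proposition~\ref{psparse}}

We may assume that $\#Z\ge k=8m^4$. Let $T$ be the minimum of $\hh\diam B$ over the $k$-element subsets $B\subset Z$. Proposition~\ref{pshort} gives $T\ge m^{-c_2}$. By Proposition~\ref{pprog}, after an affine change of variable $Z$ contains a set $B'\subset\{0,\ldots,L\}$ of $m^2$ elements, where $\log L\le m^{O(1)}\log(2+T)$ and $\hh\le T$. We may assume that $\lambda_1=1$.

Consider the set of $(\beta,g)\in\Gm^s\times\mathbb A^m$ such that $\beta_1=1$ and $\sum_i\xi_{ia}g_i(a)\beta_i^a$ is a primitive vanishing sum for all $a\in B'$. It contains $(\lambda,f)$ and is stable under $\Gal(\Qb/\Qab)$. It is open in a variety defined by equations of degree at most $L+1$, so it has at most $(L+1)^{2m}$ irreducible components. Lemma~\ref{lwr}, applied to their function fields, shows that $\beta$ is constant on each of them. Therefore
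$$
D:=[\Qab(\lambda):\Qab]\le(L+1)^{2m},\qquad\hh\ge(c_1D^2)^{-1}.
$$

Now apply Proposition~\ref{pkummer}, and map the most populated coset of $\frac1n\Z$ onto~$\Z$. This divides $\hh$ by $n\le(c_1D^2T)^{s^2}$. In the new variable,
$$
\#(Z\cap\Z)\ge\frac{\#Z}{32m^2},\qquad 1+\log^+\frac1\hh\le m^{O(1)}\log(2+T)\le m^{c_5}T .
$$
Put $n_0=\lceil16\Lambda^2m^{c_5}\rceil$, and let $Z_1$ consist of every $(kn_0)$-th element of $Z\cap\Z$ in increasing order. For distinct $a,b\in Z_1$, the definition of~$T$ gives $x:=|a-b|\hh\ge n_0T\ge16\Lambda^2$. Hence
$$
\log(2+|a-b|)\le\log(2+x)+\log^+(1/\hh)\le2\sqrt x+m^{c_5}T\le x/\Lambda ,
$$
so $Z_1$ is $\Lambda$-sparse. \qed

\section{Exceptional scales}\label{sscales}

The \emph{scale} of a non-zero integer~$t$ is $\lfloor\log|t|\rfloor$. In this section we show that the numbers $\lambda_i^t$ can satisfy linear relations of small height only for $t$ in a few scales.

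\subsection{The Subspace Theorem}

Let $\K$ be a number field, with absolute values $\|\cdot\|_v$ normalized so that $\h(x)=\sum_v\log\max_i\|x_i\|_v$. Let $n\ge2$. For each place~$v$ choose $n$ distinct forms $L_{iv}$ among $X_1,\ldots,X_n$, $X_1+\cdots+X_n$, and real weights~$e_{iv}$. We require that $L_{iv}=X_i$ and $e_{iv}=0$ for almost all~$v$, and that
$$
\sum_ie_{iv}=0\quad\text{for all }v,\qquad\sum_v\max_ie_{iv}\le1 .
$$
Put $H_Q(x)=\prod_v\max_i\|L_{iv}(x)\|_vQ^{-e_{iv}}$. Over a finite extension~$\L$ one uses, at a place $w\mid v$, the same forms and the weights $e_{iv}[\L_w:\K_v]/[\L:\K]$. This defines $H_Q$ on~$\Qb^n$.

The following is Theorem~1.2 of~\cite{EF13}, combined with the description of the exceptional subspace given right after it.

\begin{theorem}[Evertse, Ferretti]\label{thef}
Let $0<\delta\le1$ and $\omega=\delta^{-1}\log6n$. There are a non-empty set $I_0\subset\{1,\ldots,n\}$ and at most $10^54^nn^{10}\delta^{-2}\log(6n/\delta)$ intervals $[Q_j,Q_j^\omega)$ with the following property. If $Q\ge n^{1/\delta}$ lies in none of them, then every $x\in\Qb^n$ with $H_Q(x)\le Q^{-\delta}$ satisfies $\sum_{i\in I_0}x_i=0$.
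\end{theorem}

\begin{lemma}\label{lef}
Let $n\ge1$ and $\mu_0,\ldots,\mu_n\in\Qb^\times$. The integers~$t$ for which there is a primitive vanishing sum $\sum_i\alpha_i\mu_i^t$ with $\alpha\in\Qb^{n+1}$ and
$$
\h(\alpha)+1\le\frac{|t|}{2n}\max_{i,j}\h(\mu_i/\mu_j)
$$
have at most $c_6^n$ different scales.
\end{lemma}

\begin{proof}
For $n=1$ there is no such~$t$, so let $n\ge2$. Since $\mu$ can be replaced by $\mu^{-1}$, it suffices to treat $t>0$. Let $\K$ contain the~$\mu_i$, and put $h=\h(\mu)$ and $l_{iv}=\log\|\mu_i\|_v$.

For each $v$ choose an index $i(v)$ maximizing $l_{iv}$, taking $i(v)=0$ whenever possible. Let $l_v$ be the mean of the $l_{iv}$ with $i\ne i(v)$. By the product formula, $\sum_vl_v=-h/n$. Writing $X_0=X_1+\cdots+X_n$, use at~$v$ the forms $X_i$ with $i\ne i(v)$, with the weights $(l_{iv}-l_v)/(2h)$. These satisfy the conditions above.

For $x=(\alpha_i\mu_i^t)_{1\le i\le n}$ and $Q=e^{2th}$ we have
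$$
\log H_Q(x)\le\h(\alpha)-\frac{th}n\le-\frac{\log Q}{4n}.
$$
By primitivity, $\sum_{i\in I_0}x_i\ne0$. Theorem~\ref{thef} with $\delta=1/(4n)$ now places $2th$ in $[1,4n\log n)$ or in one of the intervals $[\log Q_j,\omega\log Q_j)$. Each interval accounts for at most $2+\log\omega$ scales.
\end{proof}

\subsection{Elementary vectors}

Let $W\subset\Qb^s$ be a non-zero subspace. A non-zero vector of~$W$ is \emph{elementary} if its support is minimal. Every $x\in W$ is a linear combination of elementary vectors supported in $\supp x$. Define
$$
\eta(W)=\max\{\h(x): x\in W\text{ is elementary}\}.
$$
If $W$ has codimension at most~$r$, then its elementary vectors have at most $r+1$ non-zero coordinates. So for $\gamma\in(\Qb^\times)^s$ we have
\begin{equation}\label{etwist}
\eta(\gamma W)\le\eta(W)+r\max_{i,j}\h(\gamma_i/\gamma_j).
\end{equation}
We prefer $\eta$ to the usual height of a subspace because~\eqref{etwist} and the second estimate below do not involve~$s$.

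\begin{lemma}\label{lelem}
\begin{enumerate}
\item If $W\subset\Qb^s$ is spanned by vectors of height at most~$H$, then $\eta(W)\le s(H+\log s)$.
\item If $W=\sum_jW_j$, where each $W_j$ has codimension at most~$r$ and $\eta(W_j)\le H$, then $\eta(W)\le(r+1)^2\bigl(H+2\log(r+1)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An elementary vector is determined, up to a scalar, by the vanishing of $\dim W-1$ coordinates. So it is proportional to a vector of maximal minors of a basis. This proves the first item.

For the second, write $W=W_1+\langle y_1,\ldots,y_e\rangle$, where $e\le r$ and each $y_l$ is elementary in some~$W_j$. Let $x$ be elementary in~$W$, and let $S$ be the union of the supports of $x,y_1,\ldots,y_e$. Then $\#S\le(r+1)^2$.

The vector $x$ is a combination of the $y_l$ and of a vector of~$W_1$ supported in~$S$. The latter is a combination of elementary vectors of~$W_1$ supported in~$S$. Thus $x$ is an elementary vector of a subspace of $W\cap\Qb^S$ spanned by vectors of height at most~$H$. Now apply the first item in~$\Qb^S$.
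\end{proof}

\subsection{Spaces of relations of small codimension}

The function $\h(\lambda_i/\lambda_j)$ is a metric of diameter~$\hh$ on $\{1,\ldots,s\}$. The \emph{gap} of a non-empty proper subset is its distance from the complement. A \emph{widest cut} is a subset with maximal gap. In a metric space with $n\ge2$ points, the gap of a widest cut is at least $1/n$ times the diameter: order the points by their distance from one end of a diameter.

\begin{proposition}\label{pscales}
Let $I$ be a widest cut of $\{1,\ldots,s\}$. There are sets $\Sc_1=\varnothing,\Sc_2,\Sc_3,\ldots$ with $\#\Sc_r\le c_7^r$ and the following property. Let $t\in\Z$, and let $W\subset\Qb^s$ be a subspace of codimension at most~$r$. Suppose that $\alpha\cdot\lambda^t=0$ for all $\alpha\in W$, that $\alpha_I\cdot\lambda^t\ne0$ for some $\alpha\in W$, and that
\begin{equation}\label{eeta}
\eta(W)+1\le\frac{|t|\hh}{32r^4}.
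\end{equation}
Then the scale of~$t$ belongs to~$\Sc_r$.
\end{proposition}

\begin{proof}
If $r=1$, then $W$ is the hyperplane orthogonal to~$\lambda^t$. So $\eta(W)=|t|\hh$, and~\eqref{eeta} fails. For $r\ge2$ put $\eps=\hh/(16r^3)$, and fix a maximal set~$\NN$ of indices with mutual distances at least~$\eps$.

Suppose first that $\#\NN>r$, and fix $r+1$ elements of~$\NN$. They support an elementary vector~$\alpha$ of~$W$. A minimal vanishing sub-sum of the non-zero terms of $\alpha\cdot\lambda^t$ satisfies the hypothesis of Lemma~\ref{lef}, since the right side of~\eqref{eeta} is $|t|\eps/(2r)$. There are at most $2^{r+1}$ possible index sets for this sub-sum, and the assertion follows.

Now suppose that $\#\NN\le r$. For each index $i$ fix $i^*\in\NN$ at distance less than~$\eps$ from~$i$. The diameter of~$\NN$ is at least $\hh-2\eps$. Pulling back a widest cut of~$\NN$, we see that the gap of~$I$ is at least $\hh/r-4\eps$.

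Some elementary $\alpha\in W$ has $\alpha_I\cdot\lambda^t\ne0$. Split the non-zero terms of $\alpha\cdot\lambda^t$ into primitive vanishing sums. One of them, with index set~$J$, meets both $I$ and its complement. Rewrite it as
$$
\sum_{i\in J}\alpha_i'\lambda_{i^*}^t,\qquad\alpha_i'=\alpha_i(\lambda_i/\lambda_{i^*})^t .
$$
We have $\#J\le r+1$, and
$$
\h(\alpha')+1\le\eta(W)+1+(r+1)|t|\eps\le\frac{|t|\hh}{4r^2},\qquad
\max_{i,j\in J}\h\Bigl(\frac{\lambda_{i^*}}{\lambda_{j^*}}\Bigr)\ge\frac\hh r-6\eps\ge\frac\hh{2r}.
$$
So Lemma~\ref{lef} applies. There are at most $2^{2r+1}$ possibilities for the multiset $(i^*)_{i\in J}$, which completes the proof.
\end{proof}

\section{Counting}\label{scount}

Throughout this section $K\ge10^4$ is a large integer. It is an absolute constant, and will be fixed at the end of Subsection~\ref{ssrel}. We put
$$
\Lambda=K^{4s}m^4 .
$$

\subsection{The height of a span}

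Let $B$ be a set of $N$ integers, and let $x_t\in\Qb^s$ be non-zero vectors indexed by $t\in B$. For $B'\subset B$ write $W(B')$ for the span of the $x_t$ with $t\in B'$. Assume that
\begin{equation}\label{erobust}
\#B'>K^{-r}N\quad\Longrightarrow\quad\operatorname{codim}W(B')\le r\qquad(r=1,2,\ldots).
\end{equation}

\begin{lemma}\label{lspan}
Let $1\le r\le2s$. Let $B'\subset B$ lie in an interval of length~$\ell$, and suppose that
$$
\#B'>2K^{-r}N,\qquad\h(\lambda^{-t}x_t)+1\le K^{r-2s}\ell\hh\quad(t\in B').
$$
Then there is $B^*\subset B'$ with $\#B^*\ge\bigl(1-\frac1{2r}\bigr)\#B'$ such that
$$
\eta\bigl(\lambda^{-\tau}W(B^*)\bigr)\le60r^3\ell\hh
$$
for every integer~$\tau$ in the interval. Moreover, $W(B^*)$ has codimension at most~$r$.
\end{lemma}

\begin{proof}
The last assertion follows from the size of $B^*$ and~\eqref{erobust}. For the rest we use descending induction on~$r$. Note that $\ell\hh\ge1$.

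If $r\ge s$, take $B^*=B'$. The vectors $\lambda^{-\tau}x_t$ have height at most $s\ell\hh$, and Lemma~\ref{lelem} gives the bound $2s^2\ell\hh$.

If $r<s$, cut the interval into $p=480r^2$ equal pieces; note that $4rp\le K^r$. Discard the pieces containing fewer than $\#B'/(4rp)$ elements of~$B'$. Each remaining part $B_j$ of~$B'$ satisfies the hypotheses with $2r$ and $\ell/p$ in place of $r$ and~$\ell$. Let $B_j^*\subset B_j$ be given by induction, and let $B^*$ be the union of these sets. Then
$$
\#B^*\ge\Bigl(1-\frac1{4r}\Bigr)^2\#B'\ge\Bigl(1-\frac1{2r}\Bigr)\#B' .
$$
Each $W(B_j^*)$ has codimension at most $2r$, so~\eqref{etwist} gives
$$
\eta\bigl(\lambda^{-\tau}W(B_j^*)\bigr)\le480r^3\ell\hh/p+2r\ell\hh=3r\ell\hh .
$$
By the second item of Lemma~\ref{lelem},
$$
\eta\bigl(\lambda^{-\tau}W(B^*)\bigr)\le(2r+1)^2\bigl(3r\ell\hh+2\log(2r+1)\bigr)\le54r^3\ell\hh ,
$$
as required.
\end{proof}

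\subsection{Relations of small height}\label{ssrel}

\begin{proposition}\label{prel}
Let $I$ be a widest cut of $\{1,\ldots,s\}$, and let $\TT\subset\Z$ be $\Lambda$-sparse. For each $t\in\TT$ let $\alpha_t\in\Qb[z]^s$ have entries of degree less than~$m$, and put $x_t(z)=\lambda^t\alpha_t(z-t)$. Suppose that
$$
f\cdot x_t=0,\qquad f_I\cdot x_t\ne0,\qquad\h(\alpha_t)\le|t-t'|\hh/\Lambda\quad(t'\in\TT,\ t'\ne t).
$$
Then $\#\TT\le(2K)^s$.
\end{proposition}

\begin{proof}
Suppose not. We may assume that $\#\TT=(2K)^s+1$. Put $\F=\Qb(z)$.

\medskip\noindent\emph{Step 1: an extremal pair.}
Consider the pairs $(g,B)$ with $g\in\F^s$ and $B\subset\TT$ such that $g\cdot x_t=0$ and $g_I\cdot x_t\ne0$ for all $t\in B$. Choose one which maximizes $\#B\cdot(2K)^{-\#\supp g}$. Put $N=\#B$, $S=\supp g$ and $s'=\#S$. Comparison with $(f,\TT)$ gives $N>(2K)^{s'}$.

The set $S$ meets both $I$ and its complement. So $s'\ge2$, and the diameter $\hh'$ of~$S$ is at least $\hh/s$. From now on we delete the coordinates outside~$S$ from all vectors.

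Property~\eqref{erobust} holds in~$\F^S$. Indeed, suppose that the $x_t$ with $t\in B'$ span a space of codimension greater than~$r$. Its annihilator has an $(r+1)$-dimensional subspace containing~$g$. Each vector $g'$ of a reduced echelon basis of this subspace has at most $s'-r$ non-zero coordinates. For each $t\in B'$, one of these vectors satisfies $g'_I\cdot x_t\ne0$. By maximality,
$$
\#B'\le(r+1)(2K)^{-r}N\le K^{-r}N .
$$
In particular, the $x_t$ with $t\in B$ span the hyperplane~$g^\perp$.

Let $J$ be a widest cut of~$S$, and call $t\in B$ \emph{good} if $g_J\cdot x_t\ne0$. Since $g$ and $g_J$ are independent,~\eqref{erobust} shows that at most $N/K$ elements are not good.

\medskip\noindent\emph{Step 2: specialization.}
Among the subsets of~$B$ with more than $2N/K$ elements, let $B_0$ have the least diameter; call this diameter $\ell>0$. Fix $t_0\in B_0$, and replace $t$, $x_t(z)$, $g(z)$ by $t-t_0$, $\lambda^{-t_0}x_t(z+t_0)$, $\lambda^{t_0}g(z+t_0)$. We may thus assume that $0\in B_0$. After scaling, we may also assume that the coordinates of~$g$ are, up to sign, minors of the matrix $(x_t)_{t\in B}$.

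Consider the non-zero minors of this matrix and the polynomials $g_J\cdot x_t$ with $t$ good. These are at most $2(2N)^s$ non-zero polynomials of degree at most $sm$. So none of them vanishes at some integer $z_0\ge0$ with $\log(2+z_0)\le Km^2$.

Evaluate everything at~$z_0$, keeping the notation $x_t$ and~$g$. Then~\eqref{erobust} holds in~$\Qb^S$, we have $W(B)=g^\perp$, no coordinate of~$g$ is zero, and $g_J\cdot x_t\ne0$ for good~$t$.

For $t\in B$ put $t^+=\max(|t|,\ell)$. The hypotheses give $\h(\alpha_t)\le t^+\hh/\Lambda$ and $1\le\log(2+t^+)\le t^+\hh/\Lambda$. Therefore
\begin{equation}\label{eerror}
\begin{aligned}
\h(\lambda^{-t}x_t)+1&\le\h(\alpha_t)+m\log(2+|z_0-t|)+1\\
&\le2Km^3t^+\hh/\Lambda\le K^{-3s}t^+\hh' .
\end{aligned}
\end{equation}
Apply Lemma~\ref{lspan} in $\Qb^S$ to~$B_0$, with $r=1$ and $\tau=0$. The resulting space is~$g^\perp$, and hence
\begin{equation}\label{eg}
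\h(g_i/g_j)\le60\ell\hh'\qquad(i,j\in S).
\end{equation}

\medskip\noindent\emph{Step 3: heavy scales are exceptional.}
Let $\Sc_r$ be the sets given by Proposition~\ref{pscales} for $(\lambda_i)_{i\in S}$ and~$J$. Put $p_r=10^4r^7$, and let $A_\nu$ be the set of good elements of scale~$\nu$. For $1\le r<s'$, call $\nu$ \emph{$r$-heavy} if $\#A_\nu>8p_rK^{-r}N$. Call it \emph{$s'$-heavy} if $A_\nu\ne\varnothing$. We claim that
\begin{equation}\label{eheavy}
\nu\text{ is $r$-heavy and }e^\nu\ge p_r\ell\quad\Longrightarrow\quad\nu\in\Sc_r .
\end{equation}

Put $\ell'=e^\nu/p_r\ge\ell$. If $r<s'$, cover $A_\nu$ by $4p_r$ intervals of length~$\ell'$. One of them contains more than $2K^{-r}N$ elements of~$A_\nu$. By~\eqref{eerror} and the inequality $ep_r\le K^{s+r}$, Lemma~\ref{lspan} applies to these elements. It gives $t\in A_\nu$ and a space $W\subset g^\perp$ of codimension at most~$r$ such that
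$$
x_t\in W,\qquad\eta(\lambda^{-t}W)\le60r^3\ell'\hh' .
$$
If $r=s'$, then by~\eqref{eerror} the same holds for any $t\in A_\nu$ and the line $W=\langle x_t\rangle$.

Put $W'=g\lambda^{-t}W$. Every $\alpha\in W'$ satisfies $\alpha\cdot\lambda^t=0$, and $\alpha=g\lambda^{-t}x_t$ satisfies $\alpha_J\cdot\lambda^t\ne0$. By~\eqref{etwist} and~\eqref{eg},
$$
\eta(W')+1\le(60r^3+60r+1)\ell'\hh'\le\frac{|t|\hh'}{32r^4}.
$$
So~\eqref{eheavy} follows from Proposition~\ref{pscales}.

\medskip\noindent\emph{Step 4: the count.}
The range $|t|<ep_1\ell$ is covered by $O(1)$ intervals of length $\ell/2$. By the choice of~$\ell$, it contains $O(N/K)$ elements of~$B$.

Every other good element lies in some $A_\nu$ with $e^\nu\ge p_1\ell$. For such~$\nu$, let $r$ be the least index for which $\nu$ is $r$-heavy. Since $\Sc_1=\varnothing$, we have $r\ge2$, and so $\#A_\nu\le8p_{r-1}K^{1-r}N$. By~\eqref{eheavy}, at most $c_7^r+1+\log p_r$ scales $\nu$ correspond to a given~$r$. Altogether,
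$$
N\le O(N/K)+N\sum_{r\ge2}8p_{r-1}\bigl(c_7^r+1+\log p_r\bigr)K^{1-r},
$$
where the implied constant does not depend on~$K$. This is false once $K$ is a sufficiently large absolute constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thmain}}

By Subsection~\ref{ssprim} and Proposition~\ref{psparse}, it suffices to bound a $\Lambda$-sparse set $Z_1\subset Z\cap\Z$. We shall extract from it relations of the kind counted in Proposition~\ref{prel}. Fix a widest cut~$I$ of $\{1,\ldots,s\}$.

Let $B\subset Z_1$ have at least two elements, and let $t\in B$. Denote by $\RR(B,t)$ the $\Qb$-space of tuples of polynomials $p=(p_i)$ with $\deg p_i<m_i$ and
\begin{equation}\label{eR}
\sum_ip_i(a-t)\xi_{ia}\lambda_i^{a-t}=0\qquad(a\in B).
\end{equation}
It contains $f^{(t)}(z):=\lambda^tf(z+t)$. By~\eqref{esparse}, each equation~\eqref{eR} has height at most $2m\hh\diam B$. By Cramer's rule, $\RR(B,t)$ has a basis whose elements satisfy
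\begin{equation}\label{ebasis}
\h(p)\le3m^2\hh\diam B .
\end{equation}

\begin{lemma}\label{lfew}
There is an integer $\Sigma\le c_7^s+O(m\log m)$ such that, for every $t\in Z_1$, the differences $a-t$ with $a\in Z_1\smallsetminus\{t\}$ have at most $\Sigma$ different scales.
\end{lemma}

\begin{proof}
Otherwise we can choose $a_1,\ldots,a_{m+1}\in Z_1\smallsetminus\{t\}$ such that $|a_{j+1}-t|\ge384m^6|a_j-t|$ and no $a_j-t$ has its scale in the set~$\Sc_s$ of Proposition~\ref{pscales}. The spaces $\RR_j=\RR(\{t,a_1,\ldots,a_j\},t)$ decrease and have dimensions between $1$ and~$m$. So $\RR_j=\RR_{j+1}$ for some~$j$.

Put $a=a_{j+1}$ and $n=a-t$. For $p\in\RR_j$, the vector $\alpha=(\xi_{ia}p_i(n))_i$ satisfies $\alpha\cdot\lambda^n=0$. By primitivity, $\alpha_I\cdot\lambda^n\ne0$ when $p=f^{(t)}$. So this also holds for some $p$ in the basis~\eqref{ebasis} of~$\RR_j$. For this~$p$,
$$
\h(\alpha)+1\le6m^2|a_j-t|\hh+m\log(2+|n|)+1\le\frac{|n|\hh}{32s^4}.
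$$
Proposition~\ref{pscales} with $W=\langle\alpha\rangle$ puts the scale of~$n$ in~$\Sc_s$, a contradiction.
\end{proof}

\begin{lemma}\label{lblock}
Let $B\subset Z_1$ have $m$ elements, and let $t\in B$. Then there is $\alpha\in\Qb[z]^s$, with entries of degree less than~$m$, such that
$$
f^{(t)}\cdot\alpha=0,\qquad f^{(t)}_I\cdot\alpha\ne0,\qquad\h(\alpha)\le4m^3\hh\diam B .
$$
\end{lemma}

\begin{proof}
Let $M$ be the span of $\RR(B,t)$ over $\Qb(z)$. Choose a basis $p^{(1)},\ldots,p^{(e)}$ of~$M$ among the tuples~\eqref{ebasis}. The maximal minors of this basis have degree less than~$m$. Let $\Delta$ be a non-zero one.

Suppose that $f^{(t)}_I\in M$. Then $\Delta f^{(t)}_I$ is a $\Qb[z]$-linear combination of the~$p^{(l)}$, so it satisfies the equations~\eqref{eR}. This means that $\Delta(a-t)\sum_{i\in I}f_i(a)u_{ia}=0$ for all $a\in B$. By primitivity $\Delta$ has $m$ roots, which is impossible.

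So $f^{(t)}_I\notin M$, while $f^{(t)}\in M$. By Cramer's rule, $M^\perp$ is spanned by vectors whose entries are, up to sign, maximal minors or zeros. One of them is not orthogonal to~$f^{(t)}_I$, and its height is at most $s(3m^2\hh\diam B+\log m)\le4m^3\hh\diam B$.
\end{proof}

We can now finish the proof. Put $\Lambda_1=4m^3\Lambda$ and $n_1=4m\Lambda_1\Sigma+2$. Split $Z_1$ into groups of $n_1$ consecutive elements, leaving fewer than $n_1$ elements over.

Consider one group. It has an endpoint~$b$ which is a nearest endpoint for at least $2m\Lambda_1\Sigma$ of its interior elements~$a$. By Lemma~\ref{lfew}, for at least $2m\Lambda_1$ of these elements $a-b$ has one and the same scale~$\nu$. They lie in an interval of length less than $2e^\nu$. So $m$ of them form a set~$B$ with $\diam B\le e^\nu/\Lambda_1$.

Pick $t\in B$, and let $\alpha_t$ be given by Lemma~\ref{lblock}. Then $\h(\alpha_t)\le e^\nu\hh/\Lambda$, and $t$ is at distance at least~$e^\nu$ from both endpoints of its group.

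The chosen elements~$t$, one from each group, therefore satisfy the hypotheses of Proposition~\ref{prel}. Hence
$$
\#Z_1<n_1\bigl((2K)^s+1\bigr)\le e^{O(s)}m^{O(1)} ,
$$
and Theorem~\ref{thmain} follows. \qed

\section{Concluding remarks}

For fixed~$s$, the polynomial dependence on~$m$ in Theorem~\ref{thmain} is of the right kind, since linear algebra produces sequences of order at most~$m$ with $m-1$ prescribed zeros. We have made no attempt to optimize the exponent.

We have not been able to decide whether the exponential dependence on~$s$ is necessary. The best lower bound known to us is of size $m^2/2$, and comes from ordinary zeros~\cite{BB95}.

\begin{question}
Does every non-degenerate LRS of order $m\ge2$ in characteristic~$0$ have at most $m^{O(1)}$ twisted rational zeros?
\end{question}

The answer is negative if non-degeneracy is weakened to finiteness of the set of TRZs.

\begin{example}
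Let $\zeta$ be a root of unity of order $s\ge2$, and consider the degenerate LRS $U(n)=n+\sum_{j=1}^{s-1}2^j\zeta^{jn}$, of order $s+1$. Its TRZs are the rational numbers of the form $\sum_j2^j\xi_j$ with roots of unity~$\xi_j$. They are integers of absolute value less than~$2^s$, and they include the $2^{s-1}$ distinct numbers $\sum_j\pm2^j$.
\end{example}

\end{document}
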